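\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\bT}{\mathbf T}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\dd}{\mathrm d}

\begin{document}

\title[Flux loops move by curvature]{Flux loops move by curvature: a lattice derivation of curve shortening in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed loops on $\Z^d$, $d\ge2$, evolving by plaquette flips at zero temperature. For $d=2$ they are the contours of the stochastic Ising model, and for $d=3$ the flux lines of Wegner's $\Z_2$ gauge theory. The rates are those of the heat bath, except at certain self-crossings, absent when $d=2$, where the strands are paired at random. We prove that in the diffusive limit every smooth knot or link follows the heat equation $\partial_t\gamma=\frac12\partial_s^2\gamma$, with $s$ the $\ell^1$ arc-length, for as long as the solution remains regular and embedded. This is an anisotropic mean curvature flow in codimension $d-1$. Loops with a convex projection are followed until they shrink to a point, and the lifetime of a convex loop in any plane is computed exactly.

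We know of no earlier derivation of motion by curvature in codimension larger than one from a stochastic lattice dynamics. The proof does not use monotonicity, which is lost for $d\ge3$. It rests on an inequality of Brakke type that holds at all times, for every initial condition of length $O(L)$.
\end{abstract}

\maketitle

\section{Introduction}

A system quenched to low temperature orders quickly on small scales, and what remains of its evolution is the slow motion of defects. A defect carries a tension, so it should move towards its center of curvature, and a defect of size $L$ should live for a time of order $L^2$ \cite{Lifshitz,Bray}. In a ferromagnet the defects are domain walls. In a three-dimensional superconductor or gauge theory they are lines. In both cases the mathematical problem, formulated for walls by Spohn \cite{Spohn}, is to start from a local Markov dynamics and to obtain a deterministic geometric flow in the diffusive limit.

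For walls, this has been done for spin systems with Kac interactions \cite{DOPT,KS} and for Ginzburg--Landau interface models \cite{FS}. For the nearest-neighbor Ising model on $\Z^2$ at zero temperature, Lacoin, Simenhaus and Toninelli proved convergence to an anisotropic curve shortening flow, first for convex droplets \cite{LST1} and then for general smooth ones \cite{LST2}. Earlier, Chayes, Schonmann and Swindle \cite{CSS} had found the law of the area for a modified dynamics, and Dagallier \cite{Dagallier} has since studied large deviations for a related contour model. At positive temperature and in three dimensions there are bounds on relaxation times; see \cite{CMST,AT,GG}.

For lines in $\R^d$ with $d\ge3$, the derivations that we know start from a deterministic model: the Ginzburg--Landau equation \cite{AS2,Lin,JS,BOS} or a thresholding scheme \cite{LY}. There is a good reason why the lattice methods do not extend. A curve in the plane has an inside, so configurations are ordered by inclusion, and the Ising dynamics preserves this order. The proofs in \cite{LST1,LST2} compare the droplet with simpler ones at every step. A curve in space has no inside. Two loops can pass through each other, and there is no order to preserve.

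In this paper we derive the motion of line defects in every dimension. The configurations are the finite sets of edges of $\Z^d$ with even degrees, and a move flips the four edges of a plaquette, provided that this does not increase the length. Theorem \ref{th:main} says that a lattice approximation of any smooth embedded closed curve follows
\[
\partial_t\gamma=\tfrac12\,\partial_s^2\gamma,\qquad \dd s=|\dd\gamma_1|+\dots+|\dd\gamma_d|,
\]
until this flow develops a singularity or a self-intersection. For $d=2$ this is the equation of \cite{Spohn,LST2}, and we obtain a short new proof of the convergence established there. Nothing is assumed on the microscopic structure of the initial condition, apart from a bound on its length. Theorem \ref{th:weak} goes further: it constrains the evolution of an arbitrary initial condition of length $O(L)$ at all times, regardless of singularities and reconnections.

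The starting point is the following computation. Sum a smooth function $F$ over the vertices of the loop. The first order terms in the drift of this sum cancel, and what is left is the sum of $-\frac12D^2F(a,a')$ over pairs of consecutive steps $a,a'$. Flips that shorten the loop only decrease the sum, and there are $O(L)$ of them in the whole evolution. This budget forces the loop to be locally a monotone path whose steps are well shuffled. Hence $a$ and $a'$ can both be replaced by the local mean step, a vector of $\ell^1$ norm one. We never need to know what this vector is. When $F$ is the squared distance to the smooth solution, the resulting inequality closes for every possible value of it.

Several of these ideas have a history. The inequality is modeled on Brakke's \cite{Brakke}. Testing it with the squared distance is the method used for the Ginzburg--Landau equation in \cite{AS2,Lin,JS}; see also \cite{AS1}. The replacement of steps by their mean is a one-block estimate in the sense of \cite{GPV}, which we prove through the two-particle duality of the stirring process \cite{Liggett}. To exclude small stray loops we use the rectangles process of bootstrap percolation \cite{AL}. Finally, our global existence result for curves with a convex projection is an anisotropic version of a theorem of Sun \cite{Sun}, which followed work of H\"attenschweiler \cite{Hatt} and of Minar\v c\'\i k and Bene\v s \cite{MB}. We borrow from \cite{Sun} the use of Sturm's theorem and of a sine barrier.

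Two limitations should be stated at the outset. First, the questions raised in \cite{LST2} about surfaces in three dimensions and about positive temperature are not answered here. Second, for $d\ge3$ our rates differ from the plain heat bath rates at some of the vertices where the configuration crosses itself. We expect the difference to be irrelevant, but we have not proved this.

\section{Model and results}

Fix $d\ge2$. We write $|x|$ and $|x|_1$ for the Euclidean and $\ell^1$ norms. A \emph{configuration} is a finite set $\go$ of edges of $\Z^d$ such that every vertex has even degree. Its length $|\go|$ is its number of edges. For $v\in\Z^d$ let
\[
S_v=\{a\in\{\pm e_1,\dots,\pm e_d\}:\ \{v,v+a\}\in\go\},\qquad \deg v=|S_v|.
\]
The vertices of $\go$ are those of positive degree. Such a vertex is a \emph{crossing} if $\deg v\ge4$, and it is \emph{balanced} if $\sum_{a\in S_v}a=0$. We set
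\begin{equation}\label{eq:rv}
r_v=\begin{cases}\dfrac12&\text{if $v$ is balanced},\\[2mm] \dfrac1{2(\deg v-1)}&\text{otherwise}.\end{cases}
\end{equation}
To \emph{flip} a plaquette (a unit square) is to replace $\go$ by its symmetric difference with the four sides of the square. The process $(\go(t))_{t\ge0}$ flips each plaquette at rate
\begin{itemize}
\item $0$, if it contains at most one edge of $\go$;
\item $r_v$, if it contains exactly two edges of $\go$ and they meet at $v$ (a \emph{corner flip} at $v$);
\item $1/2$, if it contains exactly two edges of $\go$ and they are opposite;
\item $1$, if it contains three or four edges of $\go$ (a \emph{dissipative flip}).
\end{itemize}
Dissipative flips reduce the length by at least $2$ and the other flips preserve it. The process never leaves the smallest axis-parallel box that contains $\go(0)$.

To relate this to spins, put a spin $\sigma_p=\pm1$ on each plaquette, with formal Hamiltonian $-\sum_e\prod_{p\ni e}\sigma_p$, and let $\go$ be the set of edges $e$ where the product is $-1$. This is the Ising model for $d=2$, Wegner's gauge theory \cite{Wegner} for $d=3$, and one sector of the four-dimensional toric code \cite{DKLP} for $d=4$. The rates above are those of the zero-temperature heat bath, except for corner flips at unbalanced crossings. There, \eqref{eq:rv} amounts to pairing the edges at $v$ uniformly at random and letting each of the resulting strands flip its corner at the usual rate $1/2$. Random pairing is also a standard way of resolving flux loops in simulations \cite{ACP}. For $d=2$ every crossing is balanced, so the process is exactly the one studied in \cite{LST1,LST2}.

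For each $L\in\mathbb N$ we take a deterministic initial condition $\go^L(0)$, and we let $\Gamma^L_t\subset\R^d$ be the union of the closed edges of $\go^L(L^2t)$, scaled by $1/L$. We always assume that, for some $M$ independent of $L$,
\begin{equation}\label{eq:H}
|\go^L(0)|\le ML,\qquad \Gamma^L_0\subset[-M,M]^d .
\end{equation}
The abbreviation w.h.p.\ means ``with probability tending to $1$ as $L\to\infty$''.

\medskip

The limit flow moves each point of a curve with normal velocity
\begin{equation}\label{eq:flow}
(\partial_t\gamma)^\perp=\frac{\bk}{2\,|\bT|_1^2},
\end{equation}
where $\bT$ is the Euclidean unit tangent and $\bk$ is the curvature vector. Up to tangential motion, this is the heat equation of the introduction. A family of curves $(\Gamma_t)$ is a \emph{classical solution} if every compact time interval can be cut into finitely many closed intervals, on each of which $\Gamma_t=\gamma(\Sigma,t)$ with the following properties. The set $\Sigma$ is a finite union of circles, the maps $\gamma,\gamma_u,\gamma_{uu},\gamma_t$ are continuous, each $\gamma(\cdot,t)$ is injective with $\gamma_u\ne0$, and
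\begin{equation}\label{eq:param}
\gamma_t=\frac{\gamma_{uu}}{2|\gamma_u|_1^2}+\lambda\gamma_u
\end{equation}
for some scalar function $\lambda$. The coefficient in \eqref{eq:flow} is only Lipschitz in $\bT$, so we include an existence theorem. We say that a closed curve has a \emph{convex projection} if some linear map $P:\R^d\to\R^2$ sends it diffeomorphically onto a simple closed curve whose curvature does not vanish.

\begin{theorem}\label{th:flow}
Let $\Gamma_0\subset\R^d$ be a finite union of disjoint embedded closed curves of class $C^{2+\alpha}$, $0<\alpha<1$.
\begin{enumerate}
\item There is a unique maximal classical solution $(\Gamma_t)_{0\le t<T^*}$ of \eqref{eq:flow} starting from $\Gamma_0$, and $0<T^*<\infty$.
\item If $\Gamma_0$ is connected and has a convex projection, then $\Gamma_t$ shrinks to a point as $t\to T^*$.
\item If moreover $\Gamma_0$ bounds a region $\mathcal D$ in a translate of a two-dimensional subspace $\Pi$, then
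\begin{equation}\label{eq:lifetime}
T^*=\frac{\mathrm{Area}(\mathcal D)}{\mathrm{Area}(\{x\in\Pi:|x|_1\le1\})}.
\end{equation}
\end{enumerate}
\end{theorem}

We say that $\go^L(0)$ \emph{approximates} $\Gamma_0$ if $\Gamma_0^L$ lies within distance $o(1)$ of $\Gamma_0$ and, for large $L$, its nearest-point projection onto each component of $\Gamma_0$ has odd degree. The degree is computed modulo $2$, after splitting $\go^L(0)$ into closed walks. A lattice path that follows $\Gamma_0$ once is an example. So is, for $d=2$, the contour of the set of sites enclosed by $L\Gamma_0$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $(\Gamma_t)_{t<T^*}$ be as in Theorem \ref{th:flow}. Assume \eqref{eq:H}, and that $\go^L(0)$ approximates $\Gamma_0$.
\begin{enumerate}
\item For every $T<T^*$ and $\eta>0$, w.h.p.\ the Hausdorff distance between $\Gamma_t^L$ and $\Gamma_t$ is at most $\eta$ for all $t\le T$.
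\item Suppose that $\Gamma_t$ shrinks to a point $X$ as $t\to T^*$, and set $\Gamma_t=\{X\}$ for $t\ge T^*$. Then for every $\eta>0$, w.h.p.\ $\Gamma_t^L$ lies within distance $\eta$ of $\Gamma_t$ for all $t\ge0$. Moreover the time at which $\go^L$ becomes empty, divided by $L^2$, tends to $T^*$ in probability.
\end{enumerate}
\end{theorem}

For a coordinate plane, \eqref{eq:lifetime} is the value $\mathrm{Area}(\mathcal D)/2$ of \cite{LST2}. For the plane $x_1+x_2+x_3=0$ in $\R^3$, the denominator is the area $3\sqrt3/4$ of a regular hexagon. A circular flux loop of radius $L$ in that plane therefore lives for a time $(4\pi/(3\sqrt3)+o(1))L^2$.

Theorem \ref{th:main} follows from a statement that needs no regularity at all. Let $C^{2,1}$ be the set of functions $F$ on $\R^d\times[0,T]$ for which $F,\partial_tF,DF,D^2F$ are continuous, and put
\begin{equation}\label{eq:A}
\cA F=\partial_tF-\frac12\min_{|\tau|_1=1}D^2F(\tau,\tau).
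\end{equation}
A \emph{barrier} is a nonnegative $F\in C^{2,1}$ such that $\cA F\le CF$ for some constant $C\ge0$. The rescaled length measure of the configuration is
\[
\mu^L_t=\frac1L\sum_{v}\frac{\deg v}2\,\delta_{v/L},
\]
where the degrees are those of $\go^L(L^2t)$. We write $\mu_t^L(F)$ for the integral of $F(\cdot,t)$.

\begin{theorem}\label{th:weak}
Assume only \eqref{eq:H}, and fix $T<\infty$.
\begin{enumerate}
\item For every nonnegative $F\in C^{2,1}$ and every $\gep>0$, w.h.p.
\begin{equation}\label{eq:brakke}
\mu_t^L(F)\le\mu_0^L(F)+\int_0^t\mu_s^L(\cA F)\,\dd s+\gep\qquad\text{for all }t\le T.
\end{equation}
\item Let $F$ be a barrier such that $F(\cdot,0)\le o(1)$ uniformly on $\Gamma^L_0$. Then for every $\eta>0$, w.h.p.\ $F(x,t)<\eta$ for all $t\le T$ and all $x\in\Gamma_t^L$.
\end{enumerate}
\end{theorem}

Since the initial conditions are arbitrary, the convergence in Theorem \ref{th:weak} is uniform over all those that satisfy the hypotheses with given bounds. Otherwise a sequence of bad initial conditions would contradict the theorem.

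\subsection{Generalizations and open problems}

\begin{enumerate}[i.]
\item \emph{Other rates.} The rates of dissipative flips, of flips with two opposite edges, and of corner flips at balanced crossings can be replaced by any three positive constants. The proofs and the limit are unchanged. In particular one may pair the strands at random at every crossing.

\item \emph{The plain heat bath.} The value of $r_v$ at unbalanced crossings is used only in the identity \eqref{eq:gradient}. With $r_v=1/2$ everywhere, \eqref{eq:brakke} acquires an error of order $L^{-2}$ times the time integral of the number of such crossings. To remove this error one would have to show that the integral is $o(L^2)$.

\item \emph{Beyond $T^*$.} An embedded space curve can run into itself, and Theorem \ref{th:weak} remains valid after this happens. We do not know whether the limit is then still deterministic.
\end{enumerate}

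\section{Proof of Theorem \ref{th:flow}}

\subsection{Barriers}

The next lemma provides the only two barriers that we need. The first is the reason why we do not have to identify the local direction $\tau$ of the lattice loop.

\begin{lemma}\label{lem:barriers}
\begin{enumerate}[(i)]
\item If $(\Gamma_t)_{t\le T}$ is a classical solution, there is a barrier $F$ that equals $\frac12\mathrm{dist}(x,\Gamma_t)^2$ near $\Gamma_t$ and vanishes only on $\Gamma_t$.
\item For $X\in\R^d$ and $R>0$, the function $F=(|x-X|^2-R^2+t/d)_+^3$ is a barrier.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By compactness there is $\delta>0$ such that every $x$ within distance $2\delta$ of $\Gamma_t$ has a unique nearest point $\pi(x,t)\in\Gamma_t$, depending continuously on $(x,t)$. Write $y=x-\pi(x,t)$ and $\rho=|y|^2/2$, and evaluate $\bT$ and $\bk$ at $\pi(x,t)$. We take $\delta$ so small that $|y\cdot\bk|\le1/2$. Since $\rho$ is a minimum attained at a single point, $D\rho=y$ and $\partial_t\rho=-y\cdot\gamma_t$. Differentiating the relation $y\cdot\bT=0$ gives $D\pi=\bT\otimes\bT/(1-y\cdot\bk)$. Thus
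\[
\partial_t\rho=-\frac{y\cdot\bk}{2|\bT|_1^2},\qquad D^2\rho=I-\frac{\bT\otimes\bT}{1-y\cdot\bk},
\]
and both expressions are continuous in $(x,t)$.

Take $\tau$ with $|\tau|_1=1$ and write $\tau=(\tau\cdot\bT)\bT+\tau^\perp$. Then
\begin{equation}\label{eq:rho}
\partial_t\rho-\frac12D^2\rho(\tau,\tau)=-\frac{|\tau^\perp|^2}2+\frac{y\cdot\bk}2\left[\frac{(\tau\cdot\bT)^2}{1-y\cdot\bk}-\frac1{|\bT|_1^2}\right].
\end{equation}
The triangle inequality gives $\big|\,|\tau\cdot\bT|\,|\bT|_1-1\big|\le\sqrt d\,|\tau^\perp|$, so the bracket is $O(|y|+|\tau^\perp|)$. The right-hand side of \eqref{eq:rho} is therefore at most
\[
-\tfrac12|\tau^\perp|^2+C|y|\,(|y|+|\tau^\perp|)\le C'\rho .
\]
Now let $F=\chi(\rho)$, where $\chi$ is smooth and nondecreasing, $\chi(\rho)=\rho$ for $\rho\le\delta^2/4$, and $\chi$ is constant for $\rho\ge\delta^2/2$. Extend $F$ by that constant to the rest of space. Where $\rho\ge\delta^2/4$, the function $\cA F$ is bounded and $F\ge\delta^2/4$. Hence $F$ is a barrier.

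(ii) Let $g=|x-X|^2-R^2+t/d$. If $|\tau|_1=1$ then $|\tau|^2\ge1/d$, and so
\[
\partial_tF-\tfrac12D^2F(\tau,\tau)=3g_+^2\,(1/d-|\tau|^2)-3g_+\,(Dg\cdot\tau)^2\le0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:avoid}
If a barrier vanishes on $\Gamma_0$ at time $0$, then it vanishes along any classical solution starting from $\Gamma_0$.
\end{lemma}

\begin{proof}
It is enough to consider one time interval on which \eqref{eq:param} holds. If the claim fails, $e^{-(C+1)t}F(\gamma(u,t),t)$ has a positive maximum, attained after the initial time. At that point $DF\cdot\gamma_u=0$ and $DF\cdot\gamma_{uu}\le-D^2F(\gamma_u,\gamma_u)$. With $\tau=\gamma_u/|\gamma_u|_1$ we get
\[
(C+1)F\le\partial_tF+DF\cdot\gamma_t\le\partial_tF-\tfrac12D^2F(\tau,\tau)\le CF,
\]
which is impossible.
\end{proof}

\subsection{Existence and uniqueness}\label{sec:exist}

Uniqueness follows from Lemmas \ref{lem:barriers}(i) and \ref{lem:avoid}, since each of two solutions must be contained in the other. The bound $T^*<\infty$ follows from Lemma \ref{lem:barriers}(ii), because that barrier has no zeros for $t>dR^2$.

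For existence we use the parabolic H\"older spaces and the linear Schauder theory of \cite[Ch.~IV]{LSU}. Let $\gamma_0$ be a $C^{2+\alpha}$ parametrization of $\Gamma_0$ with $|\gamma_0(u)-\gamma_0(u')|\ge c\,\mathrm{dist}(u,u')$. Consider the convex set of maps $w$ on $\Sigma\times[0,T]$ with $w(\cdot,0)=\gamma_0$ and $\|w-\gamma_0\|_{C^{1+\alpha,(1+\alpha)/2}}\le\delta$. For $\delta$ small, each $w(\cdot,t)$ is an embedding. The coefficient $b=1/(2|w_u|_1^2)$ is then bounded away from $0$ and bounded in $C^{\alpha,\alpha/2}$, because $|\cdot|_1$ is Lipschitz.

The solution of $\gamma_t=b\gamma_{uu}$ with initial value $\gamma_0$ is bounded in $C^{2+\alpha,1+\alpha/2}$, uniformly in $w$ and in $T\le1$. By interpolation it belongs to our convex set when $T$ is small. The map $w\mapsto\gamma$ is compact. It is also continuous, by compactness and uniqueness for the linear problem. Schauder's fixed point theorem gives a solution of \eqref{eq:param} with $\lambda=0$, and part (1) is proved. Note that $T$ depends only on $c$ and on a bound for the $C^{2+\alpha}$ norm of $\gamma_0$.

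\subsection{Curves with a convex projection}

For every linear form $\ell$ on $\R^d$, the function $f=\ell(\gamma)$ solves a scalar equation $f_t=bf_{uu}+\lambda f_u$ with $b>0$. By the maximum principle, the convex hull $\cK_t$ of $\Gamma_t$ decreases with $t$. We set $\cK_{T^*}=\bigcap_{t<T^*}\cK_t$.

Call a function $f$ on the circle \emph{unimodal} if there is no level $h$ for which $f-h$ takes the signs $+,-,+,-$ at four points in cyclic order. Unimodality is preserved in time, by the classical argument of Sturm (see \cite{Angenent}). Indeed, by the weak maximum principle, each of four such points is joined to the initial time by a path on which $f-h$ keeps its sign. Paths of opposite signs cannot meet, so the four signs alternate at the initial time too.

Let $P$ be a convex projection of $\Gamma_0$. There is an open ball $\cB$ of linear maps $\R^d\to\R^2$, centered at $P$ and of radius $\gep_0$ in operator norm, all of which are convex projections of $\Gamma_0$. Let $\mathcal C$ be the open set of linear forms $\xi\cdot P'$, with $P'\in\cB$ and $\xi\in\R^2\setminus\{0\}$. Then $\ell(\gamma(\cdot,t))$ is unimodal for all $\ell\in\mathcal C$ and $t<T^*$.

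\begin{lemma}\label{lem:convex}
Let $P'\in\cB$ and $t<T^*$. If $P'\cK_t$ has nonempty interior, then $P'\gamma(\cdot,t)$ is an injective parametrization of its boundary, and $P'\gamma_u\neq0$.
\end{lemma}

\begin{proof}
We first show that if $\ell\in\mathcal C$ and $\ell(\gamma_u(u_0))=0$, then $u_0$ is a global extremum of $f=\ell(\gamma)$. If not, there are $u_1,u_2$ with $f(u_1)>f(u_0)>f(u_2)$. Orient the circle so that $u_0,u_1,u_2$ are in cyclic order. A small change of $\ell$ within $\mathcal C$ preserves these inequalities and makes $f_u(u_0)<0$. Then $f-f(u_0)$ is positive just before $u_0$, negative just after $u_0$, positive at $u_1$ and negative at $u_2$. This contradicts unimodality.

If $P'\gamma_u(u_0)=0$, take $\xi$ normal to a line through $P'\gamma(u_0)$ and an interior point of $P'\cK_t$. The form $\xi\cdot P'$ contradicts what we have just shown. So $P'\gamma$ is a regular curve, and for the same reason each of its tangent lines supports $P'\cK_t$. It is therefore a covering of the boundary of $P'\cK_t$, and by unimodality it has only one sheet.
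\end{proof}

\begin{lemma}\label{lem:collapse}
If $P'\cK_t$ has empty interior for some $P'\in\cB$ and $t\le T^*$, then $\cK_t$ is a point.
\end{lemma}

\begin{proof}
We first show that $P'\cK_t$ is a point. Let $t_1>0$ be the first time at which $P'\cK_{t_1}$ has empty interior, and suppose that it is a segment of positive length. Choose coordinates $(x,y)$ in $\R^2$ such that its relative interior contains $[0,l]\times\{0\}$. For $s<t_1$, Lemma \ref{lem:convex} shows that the part of $P'\Gamma_s$ above $[0,l]$ consists of a concave graph $y^+$ and a convex graph $y^-<y^+$.

Use $x$ as the parameter on the two corresponding arcs of $\Gamma_s$. The $x$ component of \eqref{eq:param} then forces $\lambda=0$, so that
\begin{equation}\label{eq:graph}
\partial_s\gamma=b\,\gamma_{xx},\qquad b=\frac1{2|\gamma_x|_1^2}.
\end{equation}
A fixed linear form takes the value $1$ on $\gamma_x$, so $b\le B$ for some constant $B$. As $y^+_{xx}\le0\le y^-_{xx}$, the width $w=y^+-y^-$ satisfies $\partial_sw\ge Bw_{xx}$. By comparison,
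\[
w(x,s)\ge\delta\, e^{-B\pi^2s/l^2}\sin(\pi x/l)\qquad\text{for all }s<t_1,
\]
where $\delta=\min w(\cdot,0)>0$. Hence $P'\cK_{t_1}$ has positive width at $x=l/2$, a contradiction.

Now change the second row of $P'$ slightly, to obtain $P''\in\cB$. The set $P''\cK_t$ lies in a line, so it too is a point. Thus an open set of linear forms is constant on $\cK_t$, and $\cK_t$ is a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flow}, parts (2) and (3)]
By Lemmas \ref{lem:convex} and \ref{lem:collapse}, $P'\gamma_u\ne0$ for all $P'\in\cB$ and $t<T^*$. This implies
\begin{equation}\label{eq:slope}
|P\gamma_u|\ge\gep_0|\gamma_u|,
\end{equation}
since otherwise $P-(P\gamma_u)\otimes\gamma_u/|\gamma_u|^2$ would belong to $\cB$ and annihilate $\gamma_u$.

Suppose that $\cK_{T^*}$ is not a point. By Lemma \ref{lem:collapse}, all the sets $P\cK_t$ contain a fixed disc, with center $z$ and radius $2r$. They are also uniformly bounded. For a unit vector $e\in\R^2$ put $x=e\cdot(P\gamma-z)$. Above $|x|<r$, the convex curve $P\Gamma_t$ consists of two graphs whose slopes are bounded uniformly in $t$ and $e$. By \eqref{eq:slope}, $|\gamma_x|$ is bounded on the corresponding arcs. So \eqref{eq:graph} holds on them, with $b$ between two positive constants.

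Each component $q$ of $\gamma_x$ is then a bounded weak solution of $q_t=(bq_x)_x$. By Nash's theorem \cite[Ch.~III]{LSU}, it satisfies a uniform H\"older estimate for $|x|\le 3r/4$ and $T^*/4\le t<T^*$. So does $b$. The interior Schauder estimates now bound $\gamma$ in $C^{2+\alpha'}$ for $|x|\le r/2$ and $T^*/2\le t<T^*$, with some $\alpha'>0$. As $e$ varies, these arcs cover $\Gamma_t$.

Moreover, chords and arcs are uniformly comparable on $P\Gamma_t$, and hence on $\Gamma_t$ by \eqref{eq:slope}. By Section \ref{sec:exist}, the solution restarted from $\Gamma_t$ exists for a time that stays bounded below as $t\to T^*$. This contradicts the maximality of $T^*$ and proves (2).

For (3), the curve remains in its plane because $\cK_t$ decreases. In terms of the tangent angle $\theta$, the enclosed area decreases at rate
\[
\int_{\Gamma_t}\frac{|\bk|}{2|\bT|_1^2}=\frac12\int_0^{2\pi}\frac{\dd\theta}{|\bT(\theta)|_1^2}.
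\]
This is the area of $\{x\in\Pi:|x|_1\le1\}$, written in polar coordinates.
\end{proof}

\section{Scaling limit of the loop evolution: proof of Theorem \ref{th:main}}

Inequality \eqref{eq:brakke} shows that a forbidden region contains $o(L)$ edges. To conclude that it contains none, we need the following clearing-out property. A \emph{box} is a product of closed intervals with integer endpoints, and distances between lattice sets are measured in the $\ell^\infty$ norm.

\begin{proposition}\label{prop:clear}
Let $\Lambda$ be a box, let $n\ge1$, and let $\Lambda^\circ$ be the set of points of $\Lambda$ at distance more than $4n+2$ from $\partial\Lambda$. Start the process from any configuration, and let $\sigma$ be the first time at which $\Lambda$ contains more than $n$ edges of $\go(t)$. On a suitable probability space there is a random time $\zeta$ with $\E\zeta\le C(d)\,n^2$ such that
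\[
\go(t)\text{ does not meet }\Lambda^\circ\quad\text{for }\zeta\le t<\sigma .
\]
If $\Lambda$ contains no edge of $\go(0)$, one can take $\zeta=0$.
\end{proposition}

Part (1) of Theorem \ref{th:weak} is proved in Section \ref{sec:brakke}. Proposition \ref{prop:clear} is deduced from it in Section \ref{sec:clear}.

\begin{proof}[Proof of Theorem \ref{th:weak}(2), given part (1) and Proposition \ref{prop:clear}]
We have $\mu^L_0(F)\to0$ and $\cA F\le CF$. So \eqref{eq:brakke} and Gronwall's lemma give
\begin{equation}\label{eq:smallmass}
\sup_{t\le T}\mu_t^L(F)\to0\qquad\text{in probability}.
\end{equation}
Take $(x_0,t_0)\in[-M,M]^d\times[0,T]$ with $F(x_0,t_0)\ge\eta$. Choose $\delta>0$ such that $F\ge\eta/2$ whenever $\|x-x_0\|_\infty\le\delta$ and $|t-t_0|\le\delta$. By compactness, it suffices to show that w.h.p.\ $\Gamma^L_t$ has no point with $\|x-x_0\|_\infty\le\delta/4$, for all $t\in[0,T]$ with $|t-t_0|\le\delta/2$.

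Let $\Lambda$ be the largest box contained in $L(x_0+[-\delta,\delta]^d)$. Fix $0<\gep<\delta/8$ and let $n=\lceil\gep L\rceil$. For large $L$, the set $\Lambda^\circ$ contains $L(x_0+[-\delta/4,\delta/4]^d)$. By \eqref{eq:smallmass}, w.h.p.\ $\Lambda$ contains at most $n$ edges of $\go^L(L^2t)$ for all $t\in[0,T]$ with $|t-t_0|\le\delta$.

If $t_0\le\delta$, then for large $L$ the box $\Lambda$ contains no edge at time $0$, and Proposition \ref{prop:clear} applies with $\zeta=0$. If $t_0>\delta$, we apply the proposition from time $L^2(t_0-\delta)$. The probability that $\zeta>\delta L^2/2$ is at most $C\gep^2/\delta$ for large $L$, and $\gep$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Claim (1).} Apply Theorem \ref{th:weak}(2) to the barrier of Lemma \ref{lem:barriers}(i). We find that w.h.p.\ $\Gamma_t^L$ lies within distance $\eta$ of $\Gamma_t$ for all $t\le T$.

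For the converse inclusion, we may assume that $2\eta$ is smaller than the radius of the tubular neighborhoods of the curves $\Gamma_t$. Identify $\Gamma_t$ with $\Sigma$, continuously in $t$. On the above event, the nearest-point projection maps $\Gamma^L_t$ to a cycle in $\Sigma$. Its class in $H_1(\Sigma;\Z/2\Z)$ does not change between flips, by homotopy invariance. It does not change at a flip either, because for large $L$ the flipped plaquette lies in the tubular neighborhood. So the degree on each component stays odd, and the projection is onto. Hence every point of $\Gamma_t$ is within distance $\eta$ of $\Gamma_t^L$.

\emph{Claim (2).} Fix $R>0$, and take $T<T^*$ such that $\Gamma_t$ is contained in the ball $B(X,R/2)$ for $t\ge T$. By Claim (1), w.h.p.\ the configuration is nonempty up to time $L^2T$, and $\Gamma^L_T\subset B(X,R)$. From then on, $\Gamma_t^L$ stays in $X+[-R,R]^d$. Restart the process at time $L^2T$ and use the barrier of Lemma \ref{lem:barriers}(ii). At time $2dR^2$ this barrier is at least $R^6$ everywhere. By the uniform version of Theorem \ref{th:weak}(2), w.h.p.\ $\Gamma^L_{T+2dR^2}$ is empty. Since $R$ and $T^*-T$ can be taken arbitrarily small, the claim follows.
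\end{proof}

\section{Proof of Theorem \ref{th:weak}, part (1)}\label{sec:brakke}

We first show that the configuration looks almost everywhere like an isolated monotone path. We then compute the drift of $\mu^L_t(F)$, and finally we replace the individual steps in this drift by their local average. The only a priori information is that the total number of dissipative flips is at most $|\go(0)|/2$.

\subsection{Defects are rare}

A \emph{strand} of length $r$ is a walk $(v_0,\dots,v_r)$ along pairwise distinct edges of $\go$. Its steps are $a_i=v_i-v_{i-1}$. The strand is \emph{monotone} if no two of its steps are opposite. In that case $|v_i-v_j|_1=|i-j|$ for all $i,j$. A closed strand is never monotone.

A vertex $v$ of $\go$ is a \emph{defect} if at least one of the following holds:
\begin{enumerate}[(a)]
\item $\deg v\ge4$;
\item some edge of $\go$ at $v$ and some other edge of $\go$ are opposite sides of a plaquette;
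\item $S_v=\{a,b\}$ with $a\perp b$, and $v+a+b$ is a vertex of $\go$.
\end{enumerate}
Set $N_d=60d+2$. A vertex is \emph{$r$-unstable} if it is the starting point of a strand of length at most $r$ that either is not monotone or passes through more than $N_d$ defects. Let $U_r(\go)$ be the number of $r$-unstable vertices.

\begin{lemma}\label{lem:unstable}
If $v_0$ is $r$-unstable, there is a sequence of at most $r+3$ flips of positive rate, all within distance $r+2$ of $v_0$, the last of which is dissipative.
\end{lemma}

\begin{proof}
If at some stage one of the plaquettes that we want to flip contains three or more edges, we flip it and stop. So we may assume that each of them contains exactly two.

Suppose first that the strand is not monotone. It contains a sub-strand whose first step is some $a$, whose last step is $-a$, and whose other steps are orthogonal to $a$. This sub-strand has length at least $3$, since its edges are distinct. If its length is $3$, its edges lie in one plaquette, and we are done. Otherwise we flip the corner formed by its first two edges. This transposes the first two steps, and the two new edges were absent before. Dropping the first edge, we get a shorter strand of the same kind, and we iterate.

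Suppose now that the strand is monotone and passes through more than $N_d$ defects. To each defect $v_i$ other than the two endpoints, attach a type and a unit vector $c$ as follows.
\begin{itemize}
\item If (a) holds, choose $c$ so that $\{v_i,v_i+c\}$ is an edge of $\go$ outside the strand.
\item If (a) fails and (b) holds, some edge $e$ of the strand at $v_i$ has a parallel edge $e+c\in\go$, with $c$ orthogonal to $e$. By monotonicity, $e+c$ is not in the strand.
\item Otherwise (c) holds. The fourth vertex $v'$ of the corner is not on the strand, since $|v'-v_0|_1=i$ and $v'\ne v_i$. Choose $c\in S_{v'}$.
\end{itemize}
There are $6d$ labels and more than $60d$ labeled defects. So two defects $v_i,v_j$ with $j\ge i+10$ carry the same label.

For type (a), the walk $v_i+c,v_i,\dots,v_j,v_j+c$ is a strand with first step $-c$ and last step $c$. For type (b), flip the two plaquettes. The part of the strand between them is untouched, and it now has an edge in direction $c$ attached at each end. For type (c), flip the two corners. The modified strand passes through the two fourth vertices, and the edges in direction $c$ at these vertices are not part of it. In all three cases, at most two flips produce a strand of length at most $r$ that is not monotone. The first part of the proof applies to it.
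\end{proof}

A vertex $v$ of $\go$ is \emph{$n$-regular} if there is no defect within graph distance $n$ of $v$ in $\go$, and every strand of length at most $2n$ through $v$ is monotone. The graph ball of radius $n$ around such a vertex is a monotone path with $2n$ edges. Let $B_n(\go)$ be the number of vertices of $\go$ that are not $n$-regular.

\begin{lemma}\label{lem:rare}
Under \eqref{eq:H}, for all fixed $n$ and $T$,
\[
\lim_{L\to\infty}\frac1L\,\E\int_0^TB_n(\go^L(L^2s))\,\dd s=0.
\]
\end{lemma}

\begin{proof}
All positive rates lie in $[1/(4d),1]$, and the rate of a plaquette depends only on the edges that touch it. Suppose that $v_0$ is $r$-unstable at time $t$. With probability at least $c_r>0$, the flips of Lemma \ref{lem:unstable} occur in the right order during $[t,t+1]$, before any other flip within distance $r+5$ of $v_0$. Each flip is close to a bounded number of vertices. Hence $\E U_r(\go(t))$ is at most $C_r$ times the expected number of dissipative flips during $[t,t+1]$. Integrating in $t$ gives
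\begin{equation}\label{eq:budget}
\E\int_0^\infty U_r(\go(t))\,\dd t\le C_r|\go(0)|.
\end{equation}

Now split $\go$ into edge-disjoint closed strands. Those of length at most $r$ start at $r$-unstable vertices. Cut each of the others into pieces of length $r$ and one shorter remainder. This produces at most $2|\go|/r$ pieces. A piece contains at most $N_d$ defects, unless it starts at an $r$-unstable vertex. So the number of defects is at most $2N_d|\go|/r+C_rU_r(\go)$. For $r\ge2n$ it follows that
\[
B_n(\go)\le C_n|\go|/r+C_{n,r}U_r(\go).
\]
By \eqref{eq:budget}, the quantity in the lemma is at most $C_nMT/r+C_{n,r}M/L^2$. We let $L\to\infty$ and then $r\to\infty$.
\end{proof}

\subsection{The drift}

The configuration stays in $[-M,M]^d$ after scaling, and $\mu^L_t$ has mass at most $M$. By mollification we may therefore assume that $F$ is smooth. In the rest of this section, the constants in $O(\cdot)$ may depend on $d,M,T$ and $F$, and those in $O_k(\cdot)$ also on $k$. We write $o(1)$ for a process that tends to $0$ in probability, uniformly in $t\le T$.

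At macroscopic time $s$, let $G_v$ be the symmetric bilinear form $D^2F(v/L,s)$. For $j\ge1$ define
\begin{equation}\label{eq:W}
W_j=\sum_{\text{strands of length }j+1}G_{v_0}(a_1,a_{j+1}),
\end{equation}
where the sum is over the directed strands of $\go^L(L^2s)$. Note that $W_j=O_j(L)$.

\begin{lemma}\label{lem:drift}
We have
\[
\mu^L_t(F)\le\mu_0^L(F)+\int_0^t\Big(\mu_s^L(\partial_sF)-\frac{W_1}{4L}\Big)\dd s+o(1).
\]
\end{lemma}

\begin{proof}
A dissipative flip does not increase any degree, so it does not increase $\mu^L(F)$, because $F\ge0$. A flip with two opposite edges changes no degree. A corner flip at $v$, with directions $a,b\in S_v$, moves two units of degree from $v$ to $v+a+b$. It changes $\mu^L(F)$ by
\[
\frac1L\Big[F\Big(\frac{v+a+b}L\Big)-F\Big(\frac vL\Big)\Big]=O(L^{-2}).
\]
In macroscopic time, corner flips occur at total rate $O(L^3)$. The compensated sum of their jumps is therefore a martingale of variance $O(1/L)$, and it is $o(1)$ by Doob's inequality.

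Let $D$ be the number of plaquettes containing at least three edges. The compensator of the corner flips has density
\begin{equation}\label{eq:comp}
L\sum_vr_v\sum_{\{a,b\}\subset S_v}\Big[F\Big(\frac{v+a+b}L\Big)-F\Big(\frac vL\Big)\Big]+O(D).
\end{equation}
Here the inner sum runs over all unordered pairs. Pairs with $b=-a$ contribute nothing, and $O(D)$ accounts for the pairs whose plaquette contains a third edge. Dissipative flips occur at macroscopic rate $L^2D$, so $\E\int_0^TD\,\dd s\le M/(2L)$.

We expand \eqref{eq:comp} to second order. By the definition \eqref{eq:rv}, every vertex satisfies
\begin{equation}\label{eq:gradient}
r_v\sum_{\{a,b\}\subset S_v}(a+b)=r_v(\deg v-1)\sum_{a\in S_v}a=\frac12\sum_{a\in S_v}a .
\end{equation}
Each edge appears once from each of its endpoints. The first order term in \eqref{eq:comp} is thus
\begin{align*}
\frac12\sum_v\sum_{a\in S_v}DF\Big(\frac vL\Big)\cdot a
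&=\frac14\sum_v\sum_{a\in S_v}\Big[DF\Big(\frac vL\Big)-DF\Big(\frac{v+a}L\Big)\Big]\cdot a\\
&=-\frac1{4L}\sum_v\sum_{a\in S_v}G_v(a,a)+O(1/L).
\end{align*}
The second order term is $\frac1{2L}\sum_vr_v\sum_{\{a,b\}\subset S_v}G_v(a+b,a+b)$, and the remainder is $O(1/L)$.

Each crossing contributes $O(1/L)$ to these two sums. A vertex with $S_v=\{a,b\}$ has $r_v=1/2$, and it contributes
\[
\frac1{4L}\big[G_v(a+b,a+b)-G_v(a,a)-G_v(b,b)\big]=\frac1{2L}G_v(a,b).
\]
Such a vertex is the midpoint of exactly two strands of length $2$, with steps $(-a,b)$ and $(-b,a)$. Since $G$ changes by $O(1/L)$ between neighboring vertices, \eqref{eq:comp} equals
\[
-\frac{W_1}{4L}+O\Big(D+\frac{B_1+1}L\Big).
\]
By Lemma \ref{lem:rare}, the time integral of the error is $o(1)$.
\end{proof}

\subsection{Averaging the steps}

Fix $k\ge2$, and abbreviate ``$(k+2)$-regular'' to ``regular'' and $B_{k+2}$ to $B$. A \emph{dart} is a directed edge of $\go$. A dart whose origin $v_0$ is regular is the step $a_1$ of a unique monotone strand with steps $a_0,a_1,\dots,a_{k+2}$. We write $\sum^*$ for the sum over such darts.

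Sliding a dart along its path by a bounded number of steps is injective. It maps the darts in $\sum^*$ onto themselves, up to $O_k(B)$ exceptions, and it changes $G_{v_0}$ by $O_k(1/L)$. Consequently,
\begin{equation}\label{eq:slide}
{\sum}^*G_{v_0}(a_i,a_{i'})=W_{|i-i'|}+O_k(B+1)
\end{equation}
for distinct $i,i'\in\{0,\dots,k+1\}$.

\begin{lemma}\label{lem:mix}
For $1\le j\le k$ we have $\frac1L\int_0^t(W_j-W_1)\,\dd s=o(1)$.
\end{lemma}

\begin{proof}
Let $\cL$ be the generator of the process in microscopic time, and let $1\le j\le k-1$. We claim that, with the convention $W_0=W_1$,
\begin{equation}\label{eq:dual}
\cL W_j=W_{j+1}-2W_j+W_{j-1}+O_k(B+1).
\end{equation}

Any flip changes $W_j$ by $O_k(1)$. If a flip of positive rate is not a corner flip at a regular vertex, then its plaquette contains a vertex of $\go$ that is not regular. Such flips contribute $O_k(B)$ in total.

A corner flip at a regular vertex $v$ has rate $1/2$, and the fourth vertex $v'$ of its plaquette is unoccupied. So the flip simply transposes two consecutive steps of the path through $v$. It maps the strands of length $j+1$ through $v$ bijectively onto those through $v'$, and it leaves all other strands alone.

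We now group the contributions by strand. At the cost of another $O_k(B)$, we keep the strands whose origin is regular. A strand $(v_0,\dots,v_{j+1})$ undergoes, at rate $1/2$ for each $0\le i\le j+1$, the transposition of $a_i$ and $a_{i+1}$. If these two steps are equal there is no flip, but then the transposition has no effect either. The transposition with $i=0$ also moves the origin, which changes $G_{v_0}$ by $O(1/L)$. Up to an error $O_k(B+1)$, we obtain for $j\ge2$
\begin{multline*}
\cL W_j=\frac12{\sum}^*\big[G_{v_0}(a_0,a_{j+1})+G_{v_0}(a_2,a_{j+1})\\+G_{v_0}(a_1,a_j)+G_{v_0}(a_1,a_{j+2})-4G_{v_0}(a_1,a_{j+1})\big].
\end{multline*}
For $j=1$, the transposition of $a_1$ and $a_2$ has no effect because $G_{v_0}$ is symmetric. Up to the same error,
\[
\cL W_1=\frac12{\sum}^*\big[G_{v_0}(a_0,a_2)+G_{v_0}(a_1,a_3)-2G_{v_0}(a_1,a_2)\big].
\]
In both cases, \eqref{eq:dual} follows from \eqref{eq:slide}.

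By Dynkin's formula,
\[
W_j(t)-W_j(0)-\int_0^t(\partial_sW_j+L^2\cL W_j)\,\dd s
\]
is a martingale, and its variance is $O_k(L^3)$. Both $W_j$ and $\partial_sW_j$ are $O_k(L)$. Dividing by $L^3$, we get $L^{-1}\int_0^t\cL W_j\,\dd s=o(1)$. Together with \eqref{eq:dual} and Lemma \ref{lem:rare}, this gives
\[
\frac1L\int_0^t(W_{j+1}-W_j)\,\dd s=\frac1L\int_0^t(W_j-W_{j-1})\,\dd s+o(1).
\]
The integral on the right vanishes for $j=1$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weak}(1) (conclusion)]
For a dart with regular origin, put $\tau=(a_1+\dots+a_k)/k$. Since its strand is monotone, $|\tau|_1=1$. By \eqref{eq:slide},
\[
{\sum}^*G_{v_0}(\tau,\tau)=\frac1{k^2}\sum_{\substack{1\le i,i'\le k\\ i\ne i'}}W_{|i-i'|}+O(L/k)+O_k(B+1),
\]
where $O(L/k)$ comes from the diagonal terms. Lemmas \ref{lem:rare} and \ref{lem:mix}, and the bound $W_1=O(L)$, then give
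\[
\frac1L\int_0^tW_1\,\dd s=\frac1L\int_0^t{\sum}^*G_{v_0}(\tau,\tau)\,\dd s+O(1/k)+o(1).
\]
For any function $f$, the integral $\mu^L_s(f)$ is $\frac1{2L}$ times the sum of $f(v_0/L)$ over all darts. Only $O(B)$ darts are missing from $\sum^*$. Lemma \ref{lem:drift} therefore becomes
\[
\mu_t^L(F)\le\mu_0^L(F)+\int_0^t\frac1{2L}{\sum}^*\Big[\partial_sF\Big(\frac{v_0}L,s\Big)-\frac12G_{v_0}(\tau,\tau)\Big]\dd s+O(1/k)+o(1).
\]
The bracket is at most $\cA F(v_0/L,s)$, by \eqref{eq:A}. Adding back the missing darts costs another $o(1)$. Taking $k$ large, we obtain \eqref{eq:brakke}.
\end{proof}

\section{Proof of Proposition \ref{prop:clear}}\label{sec:clear}

\subsection{Hulls}

Let $\xi$ be a finite set of edges, and regard each edge as a box. As long as two of the boxes are at distance at most $1$, replace them by the smallest box that contains both. The result is a family $H(\xi)$ of boxes at mutual distance at least $2$, which we call the \emph{hull} of $\xi$. It has the following properties.
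\begin{enumerate}[(H1)]
\item If $\xi$ is covered by boxes at mutual distance at least $2$, then each box of $H(\xi)$ is contained in one of them. This follows by induction on the mergers. In particular, $H(\xi)$ does not depend on their order.
\item Each box of $H(\xi)$ is the hull of the edges of $\xi$ that it contains.
\item The sum of $1+\mathrm{diam}$ over the boxes of $H(\xi)$ is at most $2|\xi|$, because a merger does not increase this sum.
\item A plaquette that contains two edges of $\xi$ lies in a box of $H(\xi)$. After it is flipped, each box of the new hull lies in a box of the old one, by (H1).
\end{enumerate}
By (H4), the parts of a configuration in the different boxes of its hull stay in these boxes and evolve independently.

\begin{lemma}\label{lem:life}
The expected time for a configuration of length at most $n$ to become empty is at most $C(d)\,n^2$.
\end{lemma}

\begin{proof}
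We may translate the boxes of the hull separately, keeping them at distance at least $2$, without changing the law of $(|\go(t)|)_{t\ge0}$. By (H3), we can thus assume that the configuration lies in $[0,4n]^d$.

Apply Theorem \ref{th:weak}(1) with $L=n$, $F=|x|^2$ and $T=40d^2$. We have $\cA F=-1/d$ and $\mu_0^n(F)\le16d$. Hence, with probability tending to $1$ uniformly in the configuration,
\[
\frac1d\int_0^T\frac{|\go(n^2s)|}n\,\dd s\le16d+1<\frac T{2d}.
\]
The length is nonincreasing, so on this event $|\go(n^2T)|\le n/2$. By the Markov property, there is $n_0$ such that for $n\ge n_0$ the expected time to reach length at most $n/2$ is at most $2Tn^2$.

A nonempty configuration of length less than $n_0$ contains a closed strand, and therefore an $n_0$-unstable vertex. By Lemma \ref{lem:unstable}, its length drops within unit time with probability at least $c(d)>0$. Summing over the successive halvings gives the result.
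\end{proof}

\subsection{Localization}

\begin{proof}[Proof of Proposition \ref{prop:clear}]
We may assume $\sigma>0$. Let $\xi(t)$ be the set of edges of $\go(t)$ contained in $\Lambda$. Let $N$ be the set of points of $\Lambda$ within distance $2n$ of $\partial\Lambda$. For $t<\sigma$, the boxes of $H(\xi(t))$ lie in $\Lambda$, and by (H3) their diameters are less than $2n$. We claim that each of them is contained either in $N$ or in a box of $H(\xi(0))$.

We argue by induction on the flips. A flip of a plaquette contained in $\Lambda$ preserves the claim, by (H4). Any other flip can change $\xi$ only on $\partial\Lambda$. After such a flip, a box of the new hull that meets $\partial\Lambda$ is contained in $N$. A box that does not meet $\partial\Lambda$ contains only old edges, so by (H2) and (H1) it lies in a box of the previous hull. This proves the claim.

Call a box of $H(\xi(0))$ \emph{deep} if its distance from $\partial\Lambda$ is at least $2n+2$, and let $V$ be the union of the deep boxes. The other boxes lie within distance $4n+2$ of $\partial\Lambda$. By the claim, for $t<\sigma$ every edge of $\go(t)$ is either contained in $V$, or is at distance at least $2$ from $V$ and disjoint from $\Lambda^\circ$.

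The part of $\go(t)$ in $V$ is therefore itself a configuration, and until time $\sigma$ it does not interact with the rest. We can couple it with a copy of the process started from the part of $\go(0)$ in $V$, so that the two agree before $\sigma$. Let $\zeta$ be the time at which this copy becomes empty. Its initial length is at most $n$, so $\E\zeta\le C(d)\,n^2$ by Lemma \ref{lem:life}. If $\xi(0)$ is empty, then $\zeta=0$. For $\zeta\le t<\sigma$, no edge of $\go(t)$ meets $\Lambda^\circ$.
\end{proof}

\end{document}
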